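\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{Fujita's Freeness Conjecture in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C20, Secondary 14G17, 13A35}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{pf}{Proof}

\newenvironment{steps}{\begin{enumerate}[label=(Step \arabic*),wide,labelindent=0pt,itemsep=6pt,listparindent=\parindent]}{\end{enumerate}}

\newcommand\cO{{\mathcal{O}}}
\newcommand\cK{{\mathcal{K}}}
\newcommand\bN{{\mathbb N}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
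\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fq{{\mathfrak q}}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
We prove Fujita's freeness conjecture in characteristic $p$ when $p$ is large compared with the dimension and the slope of the canonical divisor. Precisely, let $A$ be an ample divisor on a smooth projective $n$-fold $X$. If $\tau A-K_X$ is nef and $p\geq p_0(n,\tau)$, then $K_X+tA$ is base point free for $t\geq n+1$. With no assumption on $K_X$, if $p\geq p_0(n)$, then $2K_X+tA$ is base point free for $t\geq 2n+2$. Both bounds on $t$ are sharp.
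\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
Let $A$ be an ample divisor on a smooth projective variety $X$ over an algebraically closed field.
The multiple of $A$ needed to obtain a base point free linear system can be arbitrarily large, already on curves.
Fujita predicted in \cite{Fuj87} that, once $K_X$ is added, this multiple depends only on the dimension.

\begin{conj}[Fujita]
If $\dim X=n$, then $K_X+tA$ is base point free for $t\geq n+1$ and very ample for $t\geq n+2$.
\end{conj}

In characteristic zero, Angehrn and Siu \cite{AS95} proved freeness with a quadratic bound and Han \cite{Han26} with a linear one. The sharp bound was obtained in a recent preprint of OpenAI \cite{Ope26}.
In characteristic $p>0$, the conjecture holds when $A$ is itself base point free \cite{Smi97}, \cite{Kee08}.
For arbitrary $A$, it holds on surfaces that are not of general type, by the work of Shepherd-Barron \cite{SB91} and, in the quasi-elliptic case, of Chen \cite{Che21}.
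It fails in general: for every $p$ and every $t$, Gu, Zhang, and Zhang \cite{GZZ22} constructed a surface on which $K_X+tA$ has a base point.

One is thus led to ask for which varieties the conjecture survives, and what should replace it for the others.
On surfaces, Di Cerbo and Fanelli \cite{DCF15} showed that $2K_X+tA$ is base point free for $t$ larger than an absolute constant.
Murayama \cite{Mur24} conjectured that $e(n)K_X+f(n)A$ is always base point free for suitable polynomials $e$ and $f$. R\"osler \cite{Ros26} obtained partial results on threefolds and asked for the lexicographically smallest pair $(e(n),f(n))$.

In this paper, we give sharp bounds for both questions in every dimension, provided that the characteristic is large.

\begin{thm}[=Theorem~\ref{main}]\label{intro_main}
For all positive integers $n$ and $\tau$, there is an integer $p_0(n,\tau)$ with the following property.
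Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p\geq p_0(n,\tau)$, let $x\in X$ be a closed point, and let $M$ be an ample divisor. Assume that
\begin{enumerate}
\item $\tau M-K_X$ is nef; and
\item $M^d.W\geq (n+1)^d$ for every subvariety $W\ni x$ of dimension $d\geq 1$.
\end{enumerate}
Then $K_X+M$ has a Frobenius-stable section (see Definition~\ref{defn_S0}) that does not vanish at $x$.
\end{thm}

\begin{cor}[=Corollary~\ref{main_cor}]\label{intro_cor}
Let $X$ be a smooth projective variety of dimension $n$ in characteristic $p$, and let $A$ be an ample divisor on $X$.
\begin{enumerate}
\item If $\tau A-K_X$ is nef and $p\geq p_0(n,\tau)$, then $K_X+tA$ is base point free for $t\geq n+1$.
\item If $p\geq p_0(n):=p_0(n,1)$, then $2K_X+tA$ is base point free for $t\geq 2n+2$.
\end{enumerate}
\end{cor}

In particular, when $p\geq p_0(n)$, Fujita's freeness conjecture holds for all $n$-folds with $-K_X$ nef, such as Fano and Calabi--Yau varieties, and $(n+2)K_X$ is base point free whenever $K_X$ is ample.
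The volume $A^n$ is arbitrary. So these polarized varieties do not form a bounded family, and the results cannot be obtained by spreading out from characteristic zero.

Projective space shows that both bounds on $t$ are optimal.
For $n\geq 2$, the products of $\bP^{n-2}$ with the surfaces of \cite{GZZ22} show that $p_0$ must depend on $\tau$ in (1), and that $2K_X$ cannot be replaced by $K_X$ in (2), whatever the bound on $t$.
Hence the answer to R\"osler's question is $(2,2n+2)$ in each characteristic $p\geq p_0(n)$.
Our constant $p_0$ is not effective, and we do not know whether Corollary~\ref{intro_cor}(2) holds for the remaining primes. We do not treat the very ampleness part of the conjecture, which is open for complex threefolds.

To prove the theorem, we take a sequence of counterexamples with $p\to\infty$ and pass to a limit of the Taylor expansions of sections at the base points, using ultraproducts as in \cite{dFM09}.
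The limit is a vector space of formal power series in characteristic zero. It may have infinite dimension, and it need not come from any variety.
We show that it nevertheless retains condition (2) along every formal subvariety (Proposition~\ref{quadrics} and Lemma~\ref{jets}).
We then construct a formal divisor with a log canonical center at the origin (Proposition~\ref{formal}).
For this we follow the method of \cite{Ope26}: the exponential functional, its minimization over flags, and the comparison of its first variation with the Brunn--Minkowski inequality all come from there. We need this argument without algebraicity, a Hilbert polynomial, or general closed points, so we give it in full and do not use the results of \cite{Ope26}.
Finally, we return to characteristic $p$ by \cite{HY03}, and use the trace of Frobenius in place of a vanishing theorem.

\section{Preliminaries}\label{sec2}
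This section collects what we need on the trace of Frobenius, log canonical thresholds, and lattice points.
Varieties are integral and defined over an algebraically closed field $k$ of characteristic $p>0$, and $q=p^e$ denotes a power of $p$.
We write $|y|$ for the sum of the coordinates of $y\in\bR^d_{\geq 0}$.
If $V$ is a subspace of an algebra, then $V^m$ is the span of all products of $m$ elements of $V$.

\begin{defn}[\cite{Sch14}]\label{defn_S0}
Let $M$ be a divisor on a smooth projective variety $X$ of dimension $n$, and let
\[\Tr^e:F^e_*\cO_X(K_X+qM)\to\cO_X(K_X+M)\]
be the trace of Frobenius. Its images on global sections decrease with $e$. Their common value for $e\gg0$ is the space $S^0(X,K_X+M)$ of {\it Frobenius-stable sections}.
\end{defn}

Let $z_1,\dots,z_n$ be regular parameters at $x$, and trivialize $K_X+qM$ by $dz_1\wedge\dots\wedge dz_n$ and the $q$-th power of a local generator of $M$.
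Then $\Tr^e(s)$ is nonzero at $x$ if and only if the coefficient of $(z_1\cdots z_n)^{q-1}$ in $s$ is nonzero.

For an ample divisor $M$, let $\varepsilon(M)>0$ be the infimum of $M.C/\mult_xC$ over all curves $C\subset X$ and all points $x\in C$.

\begin{lem}[\cite{MS14}]\label{seshadri}
If $M$ is ample and $\varepsilon(M)>2n$, then $K_X+M$ is very ample and $S^0(X,K_X+M)$ is base point free.
\end{lem}
\begin{pf}
For the very ampleness, see \cite[Section 3]{MS14}.
If $\pi$ is the blow-up at $x$ with exceptional divisor $E$, then $\pi^*M-nE$ is ample. By Serre vanishing, the sections of $K_X+qM$ surject onto $\cO_X/\fm_x^{nq}$ for $q\gg0$. So one of them has a trace that is nonzero at $x$. \qed
\end{pf}

Next, let $R$ be an excellent regular local $\bQ$-algebra with maximal ideal $\fm$ and order function $\ord$.
By a {\it valuation} on $R$ we mean a quasi-monomial valuation that is nonnegative on $R$, possibly the trivial one. Its center is the prime ideal $\{v>0\}$, and its log discrepancy is denoted by $\ld(v)$.
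We refer to \cite{JM12} and \cite{dFM09} for valuations and log canonical thresholds in this setting. By convention, $\lct(0)=0$ and $\lct(R)=\infty$.
For a power series ring $R=\kappa[[z_1,\dots,z_n]]$ over a field, the bound $\lct(f)\geq1/\ord(f)$ reads
\begin{equation}\label{izumi}
v(f)\leq\ld(v)\ord(f)\quad\mbox{for } f\neq0,
\end{equation}
and we have
\begin{equation}\label{trunc}
|\lct(\fa)-\lct(\fb)|\leq n/N\quad\mbox{for proper ideals with }\fa+\fm^N=\fb+\fm^N.
\end{equation}

\begin{defn}
For $f=(f_1,\dots,f_r)\in R^r$ and $a\in\bR^r_{\geq0}$, we set
\[c(f,a)=\inf\{\ld(v)\mid v(f_i)\geq a_i\mbox{ for all }i\}\in[0,\infty].\]
\end{defn}

If it is finite, this infimum is attained by a monomial valuation on a log resolution of the product of the nonzero $f_i$.
If $a\neq0$ is rational and $D$ is sufficiently divisible, then
\begin{equation}\label{c_lct}
c(f,a)=D\cdot\lct\bigl(f_i^{D/a_i}\mid a_i>0\bigr).
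\end{equation}
Since $c(f,a)$ is nondecreasing and homogeneous in $a$, it is in general the supremum of $c(f,a')$ over rational $a'\leq a$.

\begin{lem}\label{thresholds}
The function $c$ has the following properties.
\begin{enumerate}
\item It is preserved by regular local homomorphisms.
\item Let $B$ be a noetherian $\bQ$-algebra and $f\in B[[z_1,\dots,z_n]]^r$. For $\fq\in\Spec B$, let $f_\fq$ be the image of $f$ over the residue field of $\fq$. Then $\{\fq\mid c(f_\fq,a)\leq\gamma\}$ is closed for every $\gamma\geq0$.
\item If $R=\kappa[[z_1,\dots,z_n]]$, then $c(f,a+a')\leq c(f,a)+c(f,a')$.
\end{enumerate}
\end{lem}
\begin{pf}
In (1) and (2), we may assume that $a$ is rational and use (\ref{c_lct}).
Then (1) holds since multiplier ideals commute with regular base change \cite[Proposition 1.9]{JM12}.
For (2), by (\ref{trunc}), the condition $\lct(\fa_\fq)\leq\gamma'$ is equivalent to $\lct(\fa_\fq+\fm^N)\leq\gamma'+n/N$ for all $N$.
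Each of these conditions involves finitely many coefficients, and it is closed by the usual semicontinuity of log canonical thresholds \cite[Section 9.5.D]{Laz04}.

For (3), we may assume that $\kappa$ is algebraically closed and that all $f_i$ lie in $\fm\setminus\{0\}$. Let
\[P(f)=\Bigl\{\lambda\in\bR^r_{\geq0}\Bigm| \sum\lambda_iv(f_i)\leq\ld(v)\mbox{ for all }v\Bigr\}\subset[0,1]^r.\]
It is enough to show that $c(f,a)=\sup_{\lambda\in P(f)}\sum\lambda_ia_i$. The inequality $\geq$ is clear. For the other one, we may assume that all $a_i$ are positive and rational.

Suppose first that the $f_i$ are polynomials. Put $\fa_i=(f_i^{D/a_i})$ and take $0<\gamma<c(f,a)/D$. The summation formula for multiplier ideals (\cite{Tak06}, \cite[Corollary 2]{JM08}) says that
\[\mathcal J\bigl((\fa_1+\dots+\fa_r)^\gamma\bigr)=\sum_{\gamma_1+\dots+\gamma_r=\gamma}\mathcal J(\fa_1^{\gamma_1}\cdots\fa_r^{\gamma_r}).\]
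The left hand side is trivial at the origin, and so is one of the summands. Then $\lambda_i=D\gamma_i/a_i$ defines a point of $P(f)$ with $\sum\lambda_ia_i=D\gamma$.

In general, let $f^{(N)}$ be the truncation of $f$ in degree $N$.
By (\ref{trunc}) and the previous case, there are $\lambda^{(N)}\in P(f^{(N)})$ with $\sum\lambda_i^{(N)}a_i\to c(f,a)$. Along a subsequence, they converge to some $\lambda$.
A nonnegative rational vector $\mu\leq(1-\eta)\lambda$, with $\eta>0$, lies in $P(f^{(N)})$ for infinitely many $N$. So it lies in $P(f)$, by (\ref{trunc}) applied to a power of $\prod f_i^{\mu_i}$. Hence $\lambda\in P(f)$. \qed
\end{pf}

Now let $k_i$, $i\in\bN$, be algebraically closed fields of characteristics $p_i\to\infty$. Fix a nonprincipal ultrafilter on $\bN$; ``for almost all $i$'' refers to it.
The ultraproduct $\kappa$ of the $k_i$ is algebraically closed of characteristic zero.
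Every sequence $f_i\in k_i[[z_1,\dots,z_n]]$ has a {\it limit} $f\in\kappa[[z_1,\dots,z_n]]$, defined coefficient by coefficient.
We write $\fm=(z_1,\dots,z_n)$ and $\fm^{[q]}=(z_1^q,\dots,z_n^q)$ over any ring of coefficients.

\begin{lem}\label{reduction}
Let $f\in\fm$ be the limit of $f_i$, and let $u$ and $b$ be positive integers such that $\lct(f)>1/u>\lct(f\fm^b)$.
Then, for almost all $i$ and all $q=p_i^e$ sufficiently large depending on $i$, we have
\[f_i^{\,r}\notin\fm^{[q]}\quad\mbox{and}\quad f_i^{\,r}\fm^{br}\subset\fm^{[q]},\quad\mbox{where } r=\lceil q/u\rceil.\]
\end{lem}
\begin{pf}
By (\ref{trunc}), we can choose $N$ and a rational number $\gamma$ with $1/u+n/N<\gamma<\lct(f)$ such that $\fa=(f)+\fm^N$ satisfies $\lct(\fa\fm^b)<1/u$.
The ideal $\fa$ is generated by polynomials over a finitely generated $\bZ$-algebra $B\subset\kappa$.
The multiplier ideal of $\fa^\gamma$ is trivial and that of $(\fa\fm^b)^{1/u}$ lies in $\fm$.
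By \cite[Theorem 6.8]{HY03}, after inverting an element of $B$, these two multiplier ideals reduce to the corresponding test ideals at all closed points of $\Spec B$.
Recall from \cite{BMS08} that the test ideal of $\fb^\gamma$ lies in $\fm$ if and only if $\fb^{\lceil\gamma q\rceil}\subset\fm^{[q]}$ for all $q$.

Since $B$ is finitely presented, the inclusion $B\subset\kappa$ comes from homomorphisms $B\to k_i$, which send $\fa$ to $\fa_i=(f_i)+\fm^N$, for almost all $i$.
The image of $B$ in $k_i$ is a finitely generated domain, so an element of it is zero if and only if it vanishes at all closed points.
A containment in $\fm^{[q]}$ amounts to the vanishing of some coefficients. Therefore $(\fa_i\fm^b)^{\lceil q/u\rceil}\subset\fm^{[q]}$ for all $q$, and the test ideal of $\fa_i^\gamma$ is trivial.

The first fact gives the required inclusion. The second one gives $\fpt(\fa_i)\geq\gamma$, where $\fpt(\fb)=\lim_q\max\{r\mid\fb^r\not\subset\fm^{[q]}\}/q$.
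Since $\fpt(\fa_i)\leq\fpt(f_i)+\fpt(\fm^N)$ and $\fpt(\fm^N)=n/N$, we get $\fpt(f_i)>1/u$. \qed
\end{pf}

\begin{lem}\label{lattice}
For a finite set $\Gamma\subset\bN^d$, put $\rho(\Gamma)=(d!\,\#\Gamma)^{1/d}$. Then
\begin{enumerate}
\item $\rho(\Gamma+\Gamma'+\{0,1\}^d)\geq\rho(\Gamma)+\rho(\Gamma')$ if $\Gamma$ and $\Gamma'$ are nonempty; and
\item $\sum_{\alpha\in\Gamma}(|\alpha|+d/2)\geq\frac{d}{d+1}\rho(\Gamma)\,\#\Gamma$.
\end{enumerate}
\end{lem}
\begin{pf}
Part (1) is the Brunn--Minkowski inequality for $\Gamma+[0,1]^d$ and $\Gamma'+[0,1]^d$.
The left hand side of (2) is the integral of $|y|$ over $\Gamma+[0,1]^d$. Among subsets of $\bR^d_{\geq0}$ of the same volume, this integral is smallest for the simplex $\{|y|\leq\rho(\Gamma)\}$. \qed
\end{pf}

\section{Fujita's Freeness Conjecture in Large Characteristic}\label{sec3}
We begin with a crude bound, valid for every $p$, which provides coordinates and equations of bounded degree.
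Step 2 of its proof is modeled on regularity bounds in terms of annihilators of cohomology \cite{NS98}, and Step 3 on \cite{Mum70}.

\begin{prop}\label{quadrics}
For all positive integers $n$ and $\tau$, there is an integer $\ell_0$ with the following property.
If $M$ is an ample divisor on a smooth projective $n$-fold $X$ and $\tau M-K_X$ is nef, then, for some $\ell\leq\ell_0$, the system $|\ell M|$ embeds $X$ as a set-theoretic intersection of quadrics.
\end{prop}
\begin{pf}
We first find a multiple that works, and then bound it.
\begin{steps}
\item (Preparation.) Let $\varepsilon=\varepsilon(M)$, let $\ell_1$ be the least integer greater than $\tau+2n/\varepsilon$, and put $B=\ell_1M$.
Then $B-K_X$ is ample and $\varepsilon(B-K_X)>2n$. By Lemma~\ref{seshadri}, $B$ is very ample and $S=S^0(X,B)$ is base point free.

\item We claim that $H^i(X,tB)=0$ for $1\leq i\leq n$ and $t\geq2(n-i)+1$.
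For $g\in S$ and any $e$, write $g=\Tr^e(g_e)$. Multiplication by $g$ factors as
\[\cO_X((t-1)B)\xrightarrow{\ s\mapsto g_es^q\ }F^e_*\cO_X\bigl(K_X+q(tB-K_X)\bigr)\xrightarrow{\ \Tr^e\ }\cO_X(tB).\]
By Serre vanishing, it is zero on $H^i$ for $i,t\geq1$.
Thus $H^i(X,tB)$ injects into $H^{i+1}(X,\cK)$, where $\cK$ is the kernel of the surjection $S\otimes\cO_X((t-1)B)\to\cO_X(tB)$.
By the Koszul resolution of $\cK$, this group vanishes if $H^{i+l}(X,(t-l-1)B)=0$ for all $l\geq1$. The claim follows by descending induction on $i$.

\item Put $G=2nB$ and $H=(n+2)G$, so that $H^i(X,tG)=0$ for $i,t\geq1$.
We claim that $X$, embedded by $|H|$, is the zero set of the $2\times2$ minors of the multiplication table $H^0(G)\times H^0((n+1)G)\to H^0(H)$.
These quadrics vanish on $X$. Conversely, a point of their zero set is a nonzero functional $\phi$ on $H^0(H)$ that kills $U\cdot H^0((n+1)G)$ for some hyperplane $U\subset H^0(G)$.
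As $G$ is very ample, the base ideal $\fb$ of $U$ is $\cO_X$ or the ideal of a reduced point $y$. The Koszul complex
\[\dots\to\textstyle\bigwedge^2U\otimes\cO_X(nG)\to U\otimes\cO_X((n+1)G)\to\fb\otimes\cO_X(H)\to0\]
is surjective on the right and exact off a finite set, and $H^l(X,(n+1-l)G)=0$ for $1\leq l\leq n$.
Hence $U\cdot H^0((n+1)G)=H^0(\fb\otimes\cO_X(H))$. So $\fb=\fm_y$, and $\phi$ is the evaluation at $y$.

\item It remains to bound $\ell_1$. If $\varepsilon\geq1/(\tau+1)$, then $\ell_1\leq(2n+1)(\tau+1)$.
Otherwise $\ell_1\varepsilon<2n+1$, so there are a curve $C$ and a point $x\in C$ with
\[H.C<T\mult_xC,\quad\mbox{where } T=2n(n+2)(2n+1).\]
Every section of $H$ of order at least $T$ at $x$ vanishes on $C$. Thus the linear span $\Lambda$ of $C$ has dimension less than $T'=\binom{T+n-1}{n}$.
By Step 3 and B\'ezout's theorem, an irreducible component $W\supset C$ of $X\cap\Lambda$ has degree at most $2^{T'}$.
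On the other hand, $\deg W\geq\ell_1$ since $\dim W\geq1$ and $H$ is a multiple of $\ell_1M$. Hence $\ell_1\leq2^{T'}$. \qed
\end{steps}
\end{pf}

The next lemma transfers lower bounds on degrees from subvarieties to finite subschemes that are as large as a jet of a $d$-dimensional germ. The ambient dimension does not enter. For $d\geq1$ and $j\geq D\geq2$, put
\[h(d,D,j)=\binom{j+d+1}{d+1}-\binom{j+d+1-D}{d+1}=\frac{Dj^d}{d!}+O(j^{d-1}).\]
This is the Hilbert function of a hypersurface of degree $D$ in $\bP^{d+1}$. By general projection, every $d$-dimensional projective variety of degree at least $D$ imposes at least $h(d,D,j)$ conditions on forms of degree $j$.

\begin{lem}\label{jets}
Let $X\subset\bP^r$ be a variety that is a set-theoretic intersection of quadrics, and let $x\in X$. Assume that every $d$-dimensional subvariety of $X$ through $x$ has degree at least $D$.
Put $h=h(d,D,j)$ and let $N\geq dj^h$.
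If $Z\subset\Spec(\cO_{X,x}/\fm_x^{N+1})$ is a closed subscheme of length at least $\binom{N+d}{d}$, then $Z$ imposes at least $h$ conditions on forms of degree $j$.
\end{lem}
\begin{pf}
Assume not. The Hilbert function of $Z$ is nondecreasing, so $Z$ spans a linear space $\Lambda$ of dimension less than $h$.
Let $Y\subset\Lambda$ be the scheme defined by all forms of degree $j$ that vanish on $Z$. Since $j\geq2$, we have $Y_{\mathrm{red}}\subset X$.
Any subvariety of $Y$ imposes fewer than $h$ conditions on forms of degree $j$. So $Y$ contains no $d$-dimensional subvariety through $x$, that is, $\dim_xY\leq d-1$.

Let $y_1,\dots,y_{d-1}$ be local equations of general hyperplanes through $x$. Then the ring $\cO_{Y,x}/(y_1,\dots,y_{d-1})$ has finite length, which is at most $j^h$ by B\'ezout's theorem in $\Lambda$.
Hence $\cO_Z$ is generated by $j^h$ elements as a module over $k[y_1,\dots,y_{d-1}]/(y_1,\dots,y_{d-1})^{N+1}$. Its length is therefore at most
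\[j^h\binom{N+d-1}{d-1}<\frac{N+d}{d}\binom{N+d-1}{d-1}=\binom{N+d}{d},\]
which is a contradiction. \qed
\end{pf}

We now come to the formal version of the freeness conjecture.

\begin{prop}\label{formal}
Let $\kappa$ be an algebraically closed field of characteristic zero, $R=\kappa[[z_1,\dots,z_n]]$, and $\theta$ a positive integer. Let $V\subset R$ be a $\kappa$-subspace containing $1,z_1,\dots,z_n$. Assume the following.
\begin{itemize}
\item[$(*)$] For every $\eta\in(0,1)$ and every sufficiently large $j$, there is a finite-dimensional subspace $U\subset V$ such that, for every prime $\fp$ with $d=\dim R/\fp\geq1$, the image of $U^j$ in $R/\fp$ has dimension at least $((1-\eta)\theta j)^d/d!$.
\end{itemize}
Then there are positive integers $m,b,u$ and an element $f\in V^m\cap\fm$ such that
\[\frac{m+b}{u}<\frac{n+1}{\theta}\quad\mbox{and}\quad\lct(f)>\frac1u>\lct(f\fm^b).\]
\end{prop}
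\begin{pf}
Put $t_*=(n+1)/\theta$.
\begin{steps}
\item (Preparation.) It suffices to find $m$, nonzero elements $s_1,\dots,s_r\in V^m$, and real numbers $\mu_i>0$ such that $m\sum\mu_i<t_*$ and
\begin{equation}\label{goal}
\sum\mu_iv'(s_i)\leq\ld(v')\quad\mbox{for all valuations } v',
\end{equation}
with equality for some valuation $v$ with center $\fm$.
Indeed, choose a rational number $\delta$ with $0<\delta<t_*-m\sum\mu_i$, and then positive rational numbers $\mu_i'<\mu_i$ with $\ld(v)<\sum\mu_i'v(s_i)+\delta v(\fm)$.
Let $u$ be a common denominator of $\delta$ and the $\mu_i'$. Then $b=u\delta$ and $f=\prod s_i^{u\mu_i'}$ have the required properties, with $um\sum\mu_i'$ in place of $m$.

\item (A convex body.) We use Okounkov's construction; see \cite{LM09}. Order monomials by degree and then lexicographically, and call the least exponent of a nonzero power series its {\it leading exponent}.
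Let $\Delta\subset\bR^n_{\geq0}$ be the closure of the set of all $\beta/m$, where $\beta$ is the leading exponent of an element of $V^m$.
It is convex, possibly unbounded, and contains the unit simplex. By $(*)$ for $\fp=0$, we have $\vol\Delta\geq\theta^n/n!$.

For any compact set $C$ in the interior of $\Delta$, there is a finite-dimensional $U_C\subset V$ such that, for $m\gg0$, every lattice point $\beta\in mC$ is the leading exponent of an element of $U_C^m$.
To see this, choose $\eta>0$ and leading exponents $\beta_i$ of finitely many elements $g_i\in V^{m_0}$ such that $C$ lies in the convex hull of the points $(1-\eta)\beta_i/m_0$.
Write $\beta=\sum x_i\beta_i$ with $x_i\geq0$ and $m_0\sum x_i=(1-\eta)m$. Then $\beta$ is the leading exponent of the product of $\prod g_i^{\lfloor x_i\rfloor}$ with a monomial of bounded degree.

Suppose first that $\Delta$ is the simplex $\{|y|\leq\theta\}$. For $m$ sufficiently divisible and $l=2\theta m/(2n+1)$, some $s\in V^m$ has leading exponent $(l,\dots,l)$.
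A one-parameter subgroup of the torus degenerates $s$ to its leading term, so $\lct(s)\geq1/l$ by Lemma~\ref{thresholds}(2). Also $\ord(s)=nl$ and $m/l<t_*$. So (\ref{goal}) holds with $r=1$, $\mu_1=1/l$, and $v=\ord$, and we are done.

From now on, assume that $\Delta$ is not this simplex. Then either $\vol\Delta=\infty$, or the mean of $|y|$ over $\Delta$ is strictly greater than $n\theta/(n+1)=n/t_*$.
In both cases, $\vol\Delta>e^{n\gamma/t_*}\int_\Delta e^{-\gamma|y|}dy$ for a small $\gamma>0$.
So there are a compact convex set $C$ in the interior of $\Delta$ and numbers $\delta_0>0$ and $0<t_0<t_*$ such that
\begin{equation}\label{gap}
\int_Ce^{-\delta_0|y|}\,dy>e^{n\gamma/t_0}\int_\Delta e^{-\gamma|y|}\,dy.
\end{equation}

\item (The functional.) Put $I=\int_0^1y^ne^{(1-y)\delta_0/t_*}dy$. Since $I>1/(n+1)$, we can fix $t\in(t_0,t_*)$ and $\eta\in(0,1)$ with
\begin{equation}\label{constants}
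(1-\eta)^2\theta I>1/t.
\end{equation}
By $(*)$ for $\eta/2$, there are an integer $h>n$ and a finite-dimensional $U\subset V$, containing $U_C$ and $1,z_1,\dots,z_n$, such that
\begin{equation}\label{hilbert}
\dim(\mbox{image of }U^{h-n}\mbox{ in }R/\fp)\geq\frac{((1-\eta)\theta h)^d}{d!}\quad\mbox{whenever } d=\dim R/\fp\geq1.
\end{equation}
For a valuation $v$, let $\gr^\lambda U^j$ be the graded pieces of the filtration of $U^j$ by $v$. Set
\[Z_j(v)=\sum_\lambda\dim(\gr^\lambda U^j)\,e^{-\lambda/j}\quad\mbox{and}\quad\Phi_j=\inf_v\,e^{\ld(v)/t}Z_j(v).\]
The number $Z_j(v)$ is the minimum of $\sum e^{-v(s_i)/j}$ over all bases $s$ of $U^j$. Therefore
\begin{equation}\label{Phi}
\Phi_j=\inf_{s,a}\ e^{c(s,a)/t}\sum_ie^{-a_i/j},
\end{equation}
where $s$ runs over the bases of $U^j$ and $a$ over the nonnegative vectors.

For $\xi\geq0$, the number $Z_j(\xi\ord)$ is the sum of $e^{-\xi|\beta|/j}$ over the leading exponents $\beta$ of $U^j$, and these include all $\beta$ with $|\beta|\leq j$. By (\ref{izumi}), we have $Z_j(v)\geq Z_j(\ld(v)\ord)$. Hence
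\[\#\{\beta\in\bN^n\mid|\beta|\leq\min(j,j/t)\}\leq\Phi_j\leq e^{n/t}\sum_{\beta\in\bN^n}e^{-|\beta|/j},\]
so $\liminf\Phi_j/j^n$ is positive and finite. Thus there are an integer $j_1$ and an infinite set of integers $m$ such that
\begin{equation}\label{levels}
\Phi_j\geq(1-\eta)(j/m)^n\Phi_m\quad\mbox{for all } j\geq j_1.
\end{equation}
In the rest of the proof, $m$ is a sufficiently large element of this set.

\item (Minimizers.) We show that $\Phi_m$ is attained. In (\ref{Phi}), we may assume that $a_1\geq\dots\geq a_r$, where $r=\dim U^m$. Then $c(s,a)$ depends only on $a$ and on the flag $\langle s_1\rangle\subset\langle s_1,s_2\rangle\subset\cdots$.
By Lemma~\ref{thresholds}(2) and noetherianity, it has a minimum $g(a)$ on the flag variety $\mathrm{Fl}$ of $U^m$.
The function $g$ is nondecreasing and homogeneous, hence lower semicontinuous.
If $g(a)<\infty$, then $a_r=0$ because $1\in U^m$, and $a_1\leq g(a)\max\{\ord(s)\mid0\neq s\in U^m\}$ by (\ref{izumi}).
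So the function $e^{g(a)/t}\sum e^{-a_i/m}$ has compact sublevel sets and attains its infimum. We obtain a valuation $v$ with
\[\Phi_m=e^{\ld(v)/t}Z_m(v).\]

Moreover, $\ld(v)\geq\delta_0$ for $m$ large. Otherwise, we would have
\[Z_m(\delta_0\ord)\leq\Phi_m\leq e^{n\gamma/t}Z_m(\gamma\ord)\]
for infinitely many $m$. The leading exponents of $U^m$ lie in $m\Delta$ and include the lattice points of $mC$. So dividing by $m^n$ and letting $m\to\infty$ would contradict (\ref{gap}).

Let $\fp$ be the center of $v$. In Steps 5--7, we assume that $d=\dim R/\fp\geq1$ and reach a contradiction.

\item (Expansion at the generic point of the center.) After a linear change of coordinates, $R/\fp$ is a finite extension of $R_0=\kappa[[z_1,\dots,z_d]]$. Let $\kappa'$ be the fraction field of $R/\fp$, let a bar denote reduction modulo $\fp$, and put $R'=\kappa'[[w_1,\dots,w_n]]$. The Taylor expansion
\[\sigma:R\to(R/\fp)[[w_1,\dots,w_n]],\qquad\sigma(f)=\sum_\beta\overline{\partial^\beta f}\,\frac{w^\beta}{\beta!},\]
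extends to a local homomorphism $\sigma:R_\fp\to R'$.
For $l>d$, let $g_l\in R_0[z_l]\cap\fp$ be the minimal polynomial of $\bar z_l$. Since $\partial g_l/\partial z_l\notin\fp$, the elements $w_1,\dots,w_d,\sigma(g_{d+1}),\dots,\sigma(g_n)$ form a regular system of parameters of $R'$.
It follows that the $g_l$ form a regular system of parameters of $R_\fp$, that $\sigma$ is flat, and that its closed fiber is $R'/\sigma(\fp)R'=\kappa'[[w_1,\dots,w_d]]$.
So $\sigma$ is formally smooth. As $R_\fp$ is excellent, $\sigma$ is regular by Andr\'e's theorem \cite{And74}.

Let $T:\kappa'\to\kappa'[[w_1,\dots,w_d]]$ be the homomorphism induced by $\sigma$, and extend the derivations $\partial/\partial z_1,\dots,\partial/\partial z_d$ of $R_0$ to derivations $D_1,\dots,D_d$ of $\kappa'$.
Then $T(y)=\sum_\alpha D^\alpha(y)w^\alpha/\alpha!$. Indeed, both sides are homomorphisms that agree on $R_0$ and reduce to the identity at $w=0$, and $\kappa'$ is separable algebraic over the fraction field of $R_0$.

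We claim that $T$ sends $\kappa$-linearly independent elements $y_i$ to $\kappa'$-linearly independent ones.
Otherwise, take a shortest relation $\sum\xi_iT(y_i)=0$, with $\xi_1=1$. It says that $\sum\xi_iD^\alpha(y_i)=0$ for all $\alpha$. Applying $D_l$ gives the shorter relation $\sum D_l(\xi_i)T(y_i)=0$. So all $D_l(\xi_i)$ vanish.
The common kernel of the $D_l$ is $\kappa$ on the fraction field of $R_0$. On $\kappa'$ it is therefore algebraic over $\kappa$, and so equal to $\kappa$. Thus $\xi_i\in\kappa$, which is a contradiction.

Let $\fa_\lambda=\{v\geq\lambda\}$ and $\fa_{>\lambda}=\{v>\lambda\}$ be the valuation ideals in $R_\fp$. Since $\fp\fa_\lambda\subset\fa_{>\lambda}$, each quotient $\fa_\lambda/\fa_{>\lambda}$ is a finite-dimensional $\kappa'$-vector space. Fix a basis of it, indexed by $i$.
Taking coordinates, applying $T$, and extending $\kappa'$-linearly, we get maps
\[\kappa'\otimes_\kappa\gr^\lambda U^j\to\bigoplus_i\kappa'[[w_1,\dots,w_d]],\]
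which are injective by the claim.
Order the terms $(\alpha,i)$ of the target by $|\alpha|$, then lexicographically in $\alpha$, and then by $i$. Let $\Gamma_j(\lambda,i)\subset\bN^d$ be the set of $\alpha$ such that $(\alpha,i)$ is the least term of a nonzero element of the image. Then
\begin{equation}\label{count}
\sum_i\#\Gamma_j(\lambda,i)=\dim\gr^\lambda U^j.
\end{equation}
We will bound the moment
\[Q=\sum_{\lambda,i}\ \sum_{\alpha\in\Gamma_m(\lambda,i)}|\alpha|\,e^{-\lambda/m}\]
from both sides.

\item (Lower bound.) Let $B_j\subset\bN^d$ be the set of leading exponents of the $\kappa'$-span of the series $T(\bar s)$, $s\in U^j$. Multiplication gives
\[B_j+B_{j'}\subset B_{j+j'}\quad\mbox{and}\quad\Gamma_j(\lambda,i)+B_{j'}\subset\Gamma_{j+j'}(\lambda,i).\]
As $T(\bar z_l)=\bar z_l+w_l$ for $l\leq d$, the set $B_1$ contains $0$ and the unit vectors. So $B_n\supset\{0,1\}^d$. By (\ref{hilbert}) and the claim in Step 5, we have $\rho(B_{h-n})\geq(1-\eta)\theta h$.

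Fix $(\lambda,i)$ and put $\rho_j=\rho(\Gamma_j(\lambda,i))$. This sequence is nondecreasing, and $\rho_{j+h}\geq\rho_j+(1-\eta)\theta h$ whenever $\rho_j>0$, by Lemma~\ref{lattice}(1). So, for all $j$,
\[\rho_{j+h}^{d+1}-\rho_j^{d+1}\geq(d+1)(1-\eta)\theta h\,\rho_j^d.\]
The sum of the left hand sides over $1\leq j\leq m-h$ is at most $h\rho_m^{d+1}$. By Lemma~\ref{lattice}(2), we get
\[\sum_{\alpha\in\Gamma_m(\lambda,i)}\Bigl(|\alpha|+\frac d2\Bigr)\geq d(1-\eta)\theta\sum_{j=1}^{m-h}\#\Gamma_j(\lambda,i).\]
Multiply by $e^{-\lambda/m}$, sum over $(\lambda,i)$, and use (\ref{count}). This gives
\[Q+\frac d2Z_m(v)\geq d(1-\eta)\theta\sum_{j=1}^{m-h}Z_j\Bigl(\frac jmv\Bigr).\]
For $j_1\leq j\leq m$, inequality (\ref{levels}) and $\ld(v)\geq\delta_0$ imply that
\[Z_j\Bigl(\frac jmv\Bigr)\geq e^{-j\ld(v)/(mt)}\Phi_j\geq(1-\eta)\Bigl(\frac jm\Bigr)^ne^{(1-j/m)\delta_0/t_*}Z_m(v).\]
Hence
\begin{equation}\label{lower}
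\frac{Q}{dmZ_m(v)}\geq\frac{(1-\eta)^2\theta}{m}\sum_{j=j_1}^{m-h}\Bigl(\frac jm\Bigr)^ne^{(1-j/m)\delta_0/t_*}-\frac1{2m}.
\end{equation}
The right hand side does not depend on $v$, and it tends to $(1-\eta)^2\theta I$ as $m\to\infty$.

\item (Upper bound.) For each triple $(\lambda,i,\alpha)$ with $\alpha\in\Gamma_m(\lambda,i)$, choose an element of $\kappa'\otimes_\kappa(U^m\cap\fa_\lambda)$ whose image has least term $(\alpha,i)$.
These elements form a basis $s=(s_\nu)$ of $\kappa'\otimes_\kappa U^m$; write $(\lambda_\nu,i_\nu,\alpha_\nu)$ for the triple of $s_\nu$.
Extend $\sigma$ to $\kappa'\otimes_\kappa U^m$ by $\kappa'$-linearity. All coordinates of the image of $s_\nu$ have order at least $|\alpha_\nu|$, and $\fp\fa_\lambda\subset\fa_{>\lambda}$. Thus
\[\sigma(s_\nu)\in(w_1,\dots,w_d)^{|\alpha_\nu|}\sigma(\fa_{\lambda_\nu})R'+\sigma(\fa_{>\lambda_\nu})R'.\]

Let $g$ be a finite family of nonzero elements of $R_\fp$ that contains generators of all the ideals $\fa_{\lambda_\nu}$ and $\fa_{>\lambda_\nu}$, and let $\epsilon>0$.
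By Lemma~\ref{thresholds}(1), we have $c(\sigma(g),v(g))\leq\ld(v)$. Also $c((w_1,\dots,w_d),(\epsilon,\dots,\epsilon))\leq d\epsilon$.
By Lemma~\ref{thresholds}(3) for the union of these two families, there is a valuation $v'$ on $R'$ with
\[\ld(v')\leq\ld(v)+d\epsilon,\qquad v'(\sigma(g))\geq v(g),\qquad v'(w_l)\geq\epsilon\mbox{ for } l\leq d.\]
Put $a_\nu=\lambda_\nu+\epsilon|\alpha_\nu|$. For $\epsilon$ small, we have $a_\nu\leq v(\fa_{>\lambda_\nu})$ and hence $v'(\sigma(s_\nu))\geq a_\nu$ for all $\nu$. That is,
\[c(\sigma(s),a)\leq\ld(v)+d\epsilon.\]

We now specialize to the closed point. Reorder the basis so that $a$ is nonincreasing.
Locally on $\mathrm{Fl}\times_\kappa\Spec(R/\fp)$, applying $\sigma$ to a basis adapted to the universal flag gives a family of power series in $w$.
By Lemma~\ref{thresholds}(2), the locus where $c(\,\cdot\,,a)\leq\ld(v)+d\epsilon$ is closed, and we have just seen that it meets the generic fiber over $\Spec(R/\fp)$.
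Since $\mathrm{Fl}$ is proper, it contains a $\kappa$-point of the closed fiber. Over the closed point, $\sigma$ is the substitution $z\mapsto w$.
So $U^m$ has a $\kappa$-basis $s'$ with $c(s',a)\leq\ld(v)+d\epsilon$. By (\ref{Phi}),
\[\Phi_m\leq e^{(\ld(v)+d\epsilon)/t}\sum_\nu e^{-(\lambda_\nu+\epsilon|\alpha_\nu|)/m}\]
for all small $\epsilon\geq0$, with equality at $\epsilon=0$. Differentiating at $\epsilon=0$, we get
\[\frac{Q}{dmZ_m(v)}\leq\frac1t.\]
For $m$ large, this contradicts (\ref{lower}) and (\ref{constants}). Hence $v$ has center $\fm$.

\item (Conclusion.) Choose a basis $s$ of $U^m$ with $Z_m(v)=\sum e^{-v(s_i)/m}$, and put
\[\mu_i=\frac{t\,e^{-v(s_i)/m}}{mZ_m(v)},\quad\mbox{so that } m\sum\mu_i=t<t_*.\]
Let $v'$ be any valuation on $R$. By Lemma~\ref{thresholds}(3) and (\ref{Phi}), we have
\[\Phi_m\leq e^{(\ld(v)+\epsilon\ld(v'))/t}\sum_ie^{-(v(s_i)+\epsilon v'(s_i))/m}\]
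for $\epsilon\geq0$, with equality at $\epsilon=0$. Differentiating gives (\ref{goal}).
When $v'=v$, the displayed inequality holds for all $\epsilon>-1$, since $(1+\epsilon)v$ is a valuation. So (\ref{goal}) is an equality for $v$, as required. \qed
\end{steps}
\end{pf}

We can now prove the main result.

\begin{thm}\label{main}
For all positive integers $n$ and $\tau$, there is an integer $p_0(n,\tau)$ with the following property.
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p\geq p_0(n,\tau)$, let $x\in X$ be a closed point, and let $M$ be an ample divisor. Assume that
\begin{enumerate}
\item $\tau M-K_X$ is nef; and
\item $M^d.W\geq (n+1)^d$ for every subvariety $W\ni x$ of dimension $d\geq 1$.
\end{enumerate}
Then some section in $S^0(X,K_X+M)$ does not vanish at $x$.
\end{thm}
\begin{pf}
Assume that there are counterexamples $(X_i,M_i,x_i)$ over fields $k_i$ of characteristics $p_i\to\infty$.
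\begin{steps}
\item (Preparation.) By Proposition~\ref{quadrics}, after passing to a subsequence, there is an integer $\ell$ such that $H_i=\ell M_i$ embeds $X_i$ as a set-theoretic intersection of quadrics for all $i$.
Put $\theta=\ell(n+1)$. By assumption (2), every $d$-dimensional subvariety through $x_i$ has degree at least $\theta^d$.

Trivialize $H_i$ near $x_i$ by a global section, and choose sections of $H_i$ that give regular parameters $z_1,\dots,z_n$ at $x_i$.
This identifies $H^0(X_i,H_i)$ with a subspace $V_i\subset k_i[[z_1,\dots,z_n]]$ containing $1,z_1,\dots,z_n$.
Let $\kappa$ be the ultraproduct of the $k_i$, and let $V\subset R=\kappa[[z_1,\dots,z_n]]$ be the space of limits of sequences $f_i\in V_i$. Every element of $V^m$ is a limit of elements of $V_i^m$.

\item We check that $V$ satisfies $(*)$. Given $\eta$, take $j\geq\theta^n$ so large that
\[h(d,\theta^d,j)\geq((1-\eta)\theta j)^d/d!\quad\mbox{for } 1\leq d\leq n,\]
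and take $N\geq dj^{h(d,\theta^d,j)}$ for all these $d$.
For each $i$, choose a list of $\binom{N+n}{n}$ elements of $V_i$ that span its image modulo $\fm^{N+1}$. Let $U\subset V$ be the span of their limits.

Let $\fp\subset R$ be a prime with $d=\dim R/\fp\geq1$. The ideal $J=\fp+\fm^{N+1}$ has colength at least $\binom{N+d}{d}$.
Write finitely many generators of $J$ as limits, and let $J_i\subset k_i[[z_1,\dots,z_n]]$ be generated by their $i$-th terms and $\fm^{N+1}$.
Modulo $\fm^{N+1}$, the dimension of the span of finitely many elements is determined by the vanishing of finitely many minors.
So, for almost all $i$, the ideal $J_i$ has the same colength as $J$, and the image of $V_i^j$ modulo $J_i$ has the same dimension as the image of $U^j$ in $R/J$.
By Lemma~\ref{jets} for the subscheme of $X_i$ defined by $J_i$, this dimension is at least $h(d,\theta^d,j)$. As $R/J$ is a quotient of $R/\fp$, this proves $(*)$.

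\item Let $m,b,u$ and $f\in V^m$ be given by Proposition~\ref{formal}, so that
\begin{equation}\label{budget}
(m+b)\ell<u.
\end{equation}
Write $f$ as the limit of $f_i\in V_i^m$, and fix one index $i$ for which the conclusion of Lemma~\ref{reduction} holds.
Let $q=p_i^e$ be large and $r=\lceil q/u\rceil$. Choose a monomial $z^\beta$ of maximal degree such that $g=f_i^{\,r}z^\beta\notin\fm^{[q]}$.
Then $|\beta|<br$ and $g\fm\subset\fm^{[q]}$. Therefore $g$, and any multiple of $g$ by a unit, is congruent modulo $\fm^{[q]}$ to a nonzero scalar multiple of $(z_1\cdots z_n)^{q-1}$.

\item Since $g\in V_i^{(m+b)r}$, it is the expansion of a section of $(m+b)r\ell M_i$.
By (\ref{budget}), the integer $q-(m+b)r\ell$ tends to infinity with $q$. So, for $q\gg0$, the divisor
\[K_{X_i}+\bigl(q-(m+b)r\ell\bigr)M_i\]
has a section that does not vanish at $x_i$.
Its product with $g$ is a section of $K_{X_i}+qM_i$ in which the coefficient of $(z_1\cdots z_n)^{q-1}$ is nonzero.
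The trace of this section does not vanish at $x_i$, and for $e\gg0$ it lies in $S^0(X_i,K_{X_i}+M_i)$. This contradicts the choice of $(X_i,M_i,x_i)$. \qed
\end{steps}
\end{pf}

\begin{cor}\label{main_cor}
Let $X$ be a smooth projective variety of dimension $n$ in characteristic $p$, and let $A$ be an ample divisor on $X$.
\begin{enumerate}
\item If $\tau A-K_X$ is nef and $p\geq p_0(n,\tau)$, then $K_X+tA$ is base point free for $t\geq n+1$.
\item If $p\geq p_0(n,1)$, then $2K_X+tA$ is base point free for $t\geq 2n+2$.
\end{enumerate}
\end{cor}
\begin{pf}
For (1), apply Theorem~\ref{main} to $M=tA$.
For (2), let $M=K_X+tA$. By Mori's cone theorem, which holds for smooth varieties in any characteristic \cite{Mor82}, the divisor $K_X+(n+1)A$ is nef.
So $M-(n+1)A$ is nef. Hence $M$ is ample and $M^d.W\geq(n+1)^d$ for every $d$-dimensional subvariety $W$. Since $M-K_X=tA$ is nef, Theorem~\ref{main} applies with $\tau=1$. \qed
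\end{pf}

\end{document}
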